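\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Traveling waves of the semilinear heat equation]
{Liouville-type theorem and traveling pulses for the supercritical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents for which the equation $u_t-\Delta u=u^p$ in $\R^N$ has bounded positive traveling waves. There are none if $N\le3$, or if $N\ge4$ and $p<(N+1)/(N-3)$. At $p=(N+1)/(N-3)$ we construct monotone fronts. For every larger $p$ we construct traveling pulses, that is, waves which decay in all directions. The Liouville-type theorem also yields decay estimates for waves defined in subdomains.
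\end{abstract}

\maketitle

\section{Introduction}
We study traveling waves of the semilinear heat equation
\begin{equation}\label{heat}
u_t-\Delta u=u^p,\qquad (x,t)\in\R^N\times\R,
\end{equation}
where $N\ge2$ and $p>1$. These are the nonnegative classical solutions of the form $u(x,t)=U(x',ct-x_N)$, with $x=(x',x_N)$ and $c\ne0$. Throughout the paper,
\[
n:=N-1,\qquad \alpha:=\frac2{p-1}.
\]
A reflection changes the sign of $c$, and the scaling $u\mapsto\mu^\alpha u(\mu x,\mu^2t)$ multiplies $c$ by $\mu$. All nonzero speeds are thus equivalent, and we take $c=1$. The profile then solves
\begin{equation}\label{tw}
\cP U:=U_z-\Delta U-U^p=0,\qquad X=(x',z)\in\R^n\times\R,
\end{equation}
where $\Delta$ acts on all $N$ variables. The wave is \emph{stationary} if $U_z\equiv0$. It is a \emph{pulse} if $U>0$ and $U(X)\to0$ as $|X|\to\infty$.

The results are expressed through the Sobolev and Joseph--Lundgren exponents
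\[
p_S(k):=\begin{cases}\frac{k+2}{k-2}&\text{if }k\ge3,\\ \infty&\text{if }k\le2,\end{cases}
\qquad
p_{JL}(k):=\begin{cases}1+\frac4{k-4-2\sqrt{k-1}}&\text{if }k\ge11,\\ \infty&\text{if }k\le10.\end{cases}
\]
We put $p_*:=p_S(N-1)$. Thus $p_*=\frac{N+1}{N-3}$ if $N\ge4$, and $p_*=\infty$ if $N\le3$.

\subsection{Liouville-type theorem and decay estimates}
Entire solutions of \eqref{heat} are completely understood in the subcritical range, by the work of Gidas and Spruck \cite{GS} and of Quittner \cite{Q}.

\medskip
\noindent{\bf Theorem A.} {\it Let $k\ge1$ and $1<p<p_S(k)$.

\noindent(i) The equation $-\Delta v=v^p$ has no nontrivial nonnegative classical solution in $\R^k$.

\noindent(ii) The equation $v_t-\Delta v=v^p$ has no nontrivial nonnegative classical solution in $\R^k\times\R$.}
\medskip

For $p\ge p_S(N)$, equation \eqref{heat} has bounded positive steady states. It also has time-dependent entire solutions, found by Fila and Yanagida \cite{FY}. Here $p_L(N)=1+6/(N-10)$ for $N\ge11$, and $p_L(N)=\infty$ otherwise.

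\medskip
\noindent{\bf Theorem B.} {\it

\noindent(i) If $p_S(N)\le p<p_{JL}(N)$, each positive radial steady state of \eqref{heat} is connected to zero by an entire solution.

\noindent(ii) If $p_S(N)<p<p_L(N)$, then \eqref{heat} has a bounded positive radial solution with $\|u(t)\|_\infty\to0$ as $|t|\to\infty$.}
\medskip

Pol\'a\v cik and Quittner \cite{PQ} showed that for $p>p_L(N)$ all bounded positive radial entire solutions are steady states. This theory of radial solutions does not apply to traveling waves. Multiplying \eqref{tw} by $U_z$ excludes waves of finite energy. Beyond this, to our knowledge, it has been open for $p\ge p_S(N)$ whether a nonstationary bounded traveling wave can exist.

Our first result shows that nonexistence persists past the Sobolev exponent, without any assumption of symmetry, monotonicity or decay.

\begin{theorem}\label{th1}
Let $1<p<p_*$ and let $U$ be a bounded nonnegative solution of \eqref{tw} in $\R^N$. Then $U\equiv0$.
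\end{theorem}

Let $Q_R(X)$ denote the open ball of center $X$ and radius $R$ for the parabolic distance $\max\{|x_1'-x_2'|,|z_1-z_2|^{1/2}\}$. Theorem~\ref{th1} has the following local form.

\begin{theorem}\label{th2}
Let $1<p<p_*$ and let $U$ solve \eqref{tw} in $Q_R(X)$, with $0\le U\le K$. Then
\[
U(X)\le C(N,p,K)\,R^{-2/(p-1)}.
\]
In particular, a bounded nonnegative solution of \eqref{tw} outside a compact set satisfies $U\le C(|x'|^2+|z|)^{-1/(p-1)}$ for large $|X|$.
\end{theorem}

The proof of Theorem~\ref{th1} has three steps.
\begin{enumerate}
\item A doubling argument shows that the dissipation $U_z^2$ has a definite size near every point.
\item A covering argument then bounds the superlevel sets of $U$ by the dissipation.
\item A weighted energy inequality shows that the total dissipation vanishes.
\end{enumerate}

\begin{remark}{\rm
(a) The doubling argument is that of \cite{PQS}. Its use together with the dissipation comes from \cite{Q}. The scheme (1)--(3) was used by Guo, Ouyang and Xie \cite{GOX} for the fully fractional heat equation in the subcritical range. The additional point here is that the dissipation of a wave also controls the derivative in the direction of motion. The limiting elliptic problem therefore loses one dimension.

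(b) We do not know whether boundedness can be dropped from Theorem~\ref{th1} when $p_S(N)\le p<p_*$.}
\end{remark}

\subsection{Traveling fronts and pulses}
For $p\ge p_*$, the positive solutions of $-\Delta W=W^p$ in $\R^n$ are stationary solutions of \eqref{tw}. We show that waves which really move appear at the same threshold.

\begin{theorem}\label{th3}
Let $N\ge4$ and $p=p_*$. There exist a positive radial solution $W$ of $-\Delta W=W^p$ in $\R^n$ and a bounded positive solution $U$ of \eqref{tw} such that $U_z<0$ and
\[
\lim_{z\to-\infty}\|U(\cdot,z)-W\|_\infty=\lim_{z\to+\infty}\|U(\cdot,z)\|_\infty=0.
\]
\end{theorem}

\begin{theorem}\label{th4}
Let $N\ge4$ and $p>p_*$. Then \eqref{tw} has a positive solution with $U(X)\le C(1+|X|)^{-a}$ for some $a>0$. If $p<p_{JL}(n)$, it can be chosen so that
\[
U(X)\le C(1+|x'|^2+|z|)^{-1/(p-1)}.
\]
\end{theorem}

By Theorems~\ref{th1}, \ref{th3} and \ref{th4}, \emph{equation \eqref{heat} has a nonstationary bounded traveling wave, of any prescribed speed $c\neq0$, if and only if $N\ge4$ and $p\ge(N+1)/(N-3)$.}

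The proof of Theorem~\ref{th4} treats $z$ as a time variable. Its ingredients are:
\begin{enumerate}
\item a strongly unstable backward self-similar solution in a dimension $k\le n$, which describes the region ahead of the pulse;
\item corrections of high order, which account for the term $U_{zz}$;
\item explicit barriers which leave the self-similar solution along its principal unstable direction, at a time depending on the other $n-k$ variables.
\end{enumerate}

\begin{remark}{\rm
(a) Pulses may be unexpected for a scalar equation, which is formally a gradient flow. The pulses of Theorem~\ref{th4} necessarily have infinite energy. For $N\le3$ there are no pulses for a wide class of nonlinearities (Proposition~\ref{low}), so $N=4$ is the first dimension in which they occur.

(b) We leave open whether pulses exist at the single exponent $p=p_*$.}
\end{remark}

Theorems~\ref{th3} and \ref{th4} are counterparts of the two parts of Theorem~B. From \cite{FY} we take the idea of starting from a self-similar solution whose tail lies below the singular steady state, and of passing to a lower dimension when $p$ is large (see also \cite{PQ}). Localizing a lower-dimensional self-similar profile through a slowly varying scale goes back, in a blow-up problem, to \cite{MRS}. The barriers used for Theorem~\ref{th3} are of the type familiar from fronts in cylinders \cite{BN}.

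Section~2 is devoted to Theorems~\ref{th1} and \ref{th2}. The fronts are constructed in Section~3 and the pulses in Section~4. The Appendix contains the method of barriers in the form that we need, and Proposition~\ref{low}.

\section{Liouville-type theorem and decay estimates}
In this section $1<p<p_*$. This means that
\begin{equation}\label{sigma}
\sigma:=2\alpha+2-n>0.\qquad\text{Note that }\ n+2+\sigma=2p\alpha.
\end{equation}

\begin{lemma}\label{doubling}
For $j=1,2,\dots$, let $U_j$ solve \eqref{tw} in $Q^j:=Q_{3j\rho_j}(X_j)$, with $0\le U_j\le K$ and $U_j(X_j)=\rho_j^{-\alpha}$. Then \eqref{heat} has a bounded nonnegative solution $v$ such that
\[
v(0,0)=1,\qquad v_{x_N}=-\kappa v_t\quad\text{for some }\kappa\ge0.
\]
If moreover $\rho_j^\sigma\int_{Q^j}|\partial_zU_j|^2\to0$, then $v_t\equiv0$.
\end{lemma}

\begin{proof}
Fix $j$ and put $\rho:=U_j^{-1/\alpha}\ge\rho_0:=K^{-1/\alpha}$. Start from $Y=X_j$. As long as $Q_{j\rho(Y)}(Y)$ contains a point $Y'$ with $\rho(Y')<\rho(Y)/2$, replace $Y$ by $Y'$. The total displacement is less than $2j\rho_j$, and the process stops because $\rho\ge\rho_0$. We obtain $Y_j$ and $r_j:=\rho(Y_j)\in[\rho_0,\rho_j]$ with
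\[
U_j\le2^\alpha r_j^{-\alpha}\quad\text{in }Q_{jr_j}(Y_j)\subset Q^j.
\]
Translate so that $Y_j=0$, and set
\[
v_j(x,t):=r_j^\alpha U_j(r_jx',\,r_j^2t-r_jx_N).
\]
Then $v_j$ solves the equation in \eqref{heat}, $v_j(0,0)=1$, and $\partial_{x_N}v_j=-r_j^{-1}\partial_tv_j$.

Let $D_R:=\{|x'|,|x_N|,|t|<R\}$. On $D_R$ we have $|r_j^2t-r_jx_N|\le r_j^2R(1+1/\rho_0)$. Hence, for large $j$, $v_j$ is defined in $D_R$ and satisfies there
\[
0\le v_j\le2^\alpha,\qquad
\int_{D_R}|\partial_tv_j|^2\le2R\,r_j^\sigma\int_{Q^j}|\partial_zU_j|^2
\le2R\,\rho_j^\sigma\int_{Q^j}|\partial_zU_j|^2.
\]
By interior parabolic estimates, along a subsequence $v_j\to v$ in $C^{2,1}_{loc}$ and $1/r_j\to\kappa\in[0,1/\rho_0]$. Both assertions follow.
\end{proof}

\noindent{\it Proof of Theorem~\ref{th1}.}
Suppose that $U\not\equiv0$. Then $U>0$, and $\nabla U$, $D^2U$ are bounded by elliptic estimates. Put $\rho:=U^{-1/\alpha}$. The constants below may depend on $U$, but not on $R$.

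\smallskip
{\it Step 1. Lower bound for the dissipation.} There is $A\ge1$ such that
\begin{equation}\label{diss}
\int_{Q_{A\rho(X)}(X)}U_z^2\ge A^{-1}\rho(X)^{-\sigma}\qquad\text{for all }X\in\R^N.
\end{equation}
Otherwise \eqref{diss} fails with $A=3j$ at some point $X_j$, for every $j$. Lemma~\ref{doubling} then gives a solution $v$ with $v_t\equiv0$, hence also $v_{x_N}\equiv0$. So $-\Delta v=v^p$ in $\R^n$ and $v(0)=1$, contrary to Theorem~A(i).

\smallskip
{\it Step 2. Superlevel sets.} For $R\ge1$ let
\begin{equation}\label{weight}
\omega(X):=\exp\Big(-\sqrt{1+|x'|^2/R^2}-\sqrt{1+z^2/R^4}\Big).
\end{equation}
Then $\int\omega=CR^{n+2}$, $|\nabla_{x'}\omega|\le R^{-1}\omega$ and $|\omega_z|+|\Delta\omega|\le CR^{-2}\omega$. Moreover, $\omega$ varies by at most a constant factor on parabolic balls of radius at most $5AR$. We write
\[
[g]:=\int g\omega\Big/\int\omega,\qquad D:=[U_z^2]<\infty.
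\]

Let $\tau\ge R^{-\alpha}$. If $U(X)>\tau$, then $\rho(X)<\tau^{-1/\alpha}\le R$. By the Vitali covering lemma, there are disjoint balls $Q_i=Q_{A\rho(X_i)}(X_i)$ with $U(X_i)>\tau$ whose five-fold enlargements cover $\{U>\tau\}$. From \eqref{diss} and \eqref{sigma},
\[
\int_{\{U>\tau\}}\omega\le C\sum_i\omega(X_i)\rho(X_i)^{n+2}
\le C\sum_i\rho(X_i)^{2p\alpha}\int_{Q_i}U_z^2\omega
\le C\tau^{-2p}\int U_z^2\omega.
\]
With $\tau_0:=R^{-\alpha}+D^{1/(2p)}$, we deduce that
\begin{equation}\label{Lp}
[U^{p+1}]\le\tau_0^{p+1}+CD\int_{\tau_0}^\infty\tau^{-p}\,d\tau\le C\tau_0^{p+1}.
\end{equation}

\smallskip
{\it Step 3. Energy estimates.} Multiplying \eqref{tw} by $U\omega$ and by $U_z\omega$ gives
\begin{align}
\int|\nabla U|^2\omega&=\int U^{p+1}\omega+\frac12\int U^2(\omega_z+\Delta\omega),\label{en1}\\
\int U_z^2\omega&=\int\Big(\frac{|\nabla_{x'}U|^2-U_z^2}2-\frac{U^{p+1}}{p+1}\Big)\omega_z-\int U_z\,\nabla_{x'}U\cdot\nabla_{x'}\omega.\label{en2}
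\end{align}
By \eqref{Lp} and H\"older's inequality, $[U^2]\le C\tau_0^2$. Since $R^{-2}\le\tau_0^{p-1}$, \eqref{en1} yields $[|\nabla U|^2]\le C\tau_0^{p+1}$. Using Young's inequality twice, we get from \eqref{en2}
\[
D\le CR^{-2}\big[|\nabla U|^2+U^{p+1}\big]
\le CR^{-2p\alpha}+CR^{-2}D^{\frac{p+1}{2p}}
\le CR^{-2p\alpha}+\frac D2.
\]
Therefore $\int U_z^2\omega\le CR^{n+2-2p\alpha}=CR^{-\sigma}$. Letting $R\to\infty$, we find $U_z\equiv0$, which contradicts \eqref{diss}. \qed

\medskip
\noindent{\it Proof of Theorem~\ref{th2}.}
If the estimate fails, there are solutions $0\le U_j\le K$ in $Q_{R_j}(X_j)$ with $R_j>3j\,U_j(X_j)^{-1/\alpha}$. Let $v$ and $\kappa$ be given by Lemma~\ref{doubling}. If $\kappa>0$, then $v$ is a nontrivial bounded traveling wave of speed $1/\kappa$, contrary to Theorem~\ref{th1}. If $\kappa=0$, then $v$ does not depend on $x_N$, and this contradicts Theorem~A(ii) with $k=n$. For the last assertion, take $R=\frac12\max\{|x'|,|z|^{1/2}\}$. \qed

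\section{Traveling fronts}
In this section and the next, solutions are obtained from upper and lower \emph{barriers}, as defined before Lemma~\ref{barrier}. For $V>0$ and $V+h\ge0$ we write
\begin{equation}\label{taylor}
\cP(V+h)=\cP V+\cH_Vh-\cN(V,h),\qquad \cH_V:=\partial_z-\Delta-pV^{p-1}.
\end{equation}
Here $\cN(V,h):=(V+h)^p-V^p-pV^{p-1}h$ is nonnegative by convexity.

\medskip
\noindent{\it Proof of Theorem~\ref{th3}.}
Since $p=p_S(n)$, the positive radial solutions of $-\Delta W=W^p$ in $\R^n$ are the rescalings of $(1+|x'|^2/(n(n-2)))^{-(n-2)/2}$. They all have the same $L^{p+1}$ norm.

We have $\int(|\nabla W|^2-pW^{p+1})<0$. Hence $-\Delta_{x'}-pW^{p-1}$ has a negative lowest eigenvalue, with a positive, radial, exponentially decaying eigenfunction $\psi$. Rescale $W$ so that this eigenvalue is $-3/16$, and normalize $\psi$ so that $\psi\le W$. Then
\[
\cH_W(e^{\theta z}\psi)=\big(\theta-\theta^2-\tfrac3{16}\big)e^{\theta z}\psi,
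\qquad \cN(W,-b\psi)\le C_0b^2\psi\quad\text{for }0\le b\le\tfrac12 .
\]

Let $a:=e^{z/4}$. Since $\cH_W(a\psi)=0$, the function $\underline U:=(W-a\psi)_+$ is a lower barrier. Let $B:=\max\{1,16C_0\}$ and
\[
\overline U:=\begin{cases}W-(a-Ba^2)\psi&\text{if }a\le1/(2B),\\ W-\psi/(4B)&\text{if }a\ge1/(2B).\end{cases}
\]
In the first region $\cP\overline U\ge(B/16-C_0)a^2\psi\ge0$. In the second, with $b=1/(4B)$, we have $\cP\overline U\ge(3/16-C_0b)b\psi\ge0$. At the interface, the first expression touches $\overline U$ from above. Thus $\overline U$ is an upper barrier. It lies above $\underline U$, is radial in $x'$ and is nonincreasing in $z$.

Lemma~\ref{barrier} gives a positive solution $U$ with the same three properties and $U\le\overline U$. In particular $|U-W|\le e^{z/4}\psi$. As $z\to+\infty$, $U$ decreases to a nonnegative radial solution $U_\infty<W$ of $-\Delta U_\infty=U_\infty^p$. Comparing $L^{p+1}$ norms shows that $U_\infty\equiv0$. The convergence is uniform, by Dini's theorem and the bound $U\le W$. Finally, $U_z<0$ by the strong maximum principle. \qed

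\section{Traveling pulses}
Let $p>p_S(n)$. Fix an integer $k\in[3,n]$ with $p_S(k)<p<p_{JL}(k)$, taking $k=n$ if $p<p_{JL}(n)$. Such an integer exists: the least $k$ with $p>p_S(k)$ satisfies $p\le p_S(k-1)$, and hence $p<p_{JL}(k)$. We write
\[
x'=(\eta,\xi)\in\R^k\times\R^m,\qquad m:=n-k,\qquad \gamma:=\min\{p-1,1\}.
\]
If $m=0$, the variable $\xi$ is absent. Let $L:=(\alpha(k-2-\alpha))^{1/(p-1)}$, so that $L|\eta|^{-\alpha}$ is the singular steady state in $\R^k$.

\subsection{A strongly unstable self-similar solution}
Backward self-similar profiles solve
\begin{equation}\label{profile}
\cA_0w+w^p=0\quad\text{in }\R^k,\qquad \cA_0:=\Delta_y-\frac y2\cdot\nabla_y-\frac\alpha2.
\end{equation}
The following facts come from \cite{T,Le,BQ} and later work. They are collected, with references, in \cite[Section 2.4]{PQ}.

\medskip
\noindent{\bf Theorem C.} {\it Let $p_S(k)<p<p_{JL}(k)$. For each $j\ge2$, equation \eqref{profile} has a bounded, positive, radially decreasing solution $w_j$ such that $w_j(r)-Lr^{-\alpha}$ has exactly $j$ zeros. Moreover $r^\alpha w_j(r)\to\ell_j\in(0,\infty)\setminus\{L\}$ as $r\to\infty$, and $w_j(0)\to\infty$ as $j\to\infty$.}
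\medskip

For a bounded solution $w$, the operator $\cA:=\cA_0+pw^{p-1}$ is self-adjoint with compact resolvent in $L^2(e^{-|y|^2/4}dy)$. We denote its largest eigenvalue by $\lambda$ and a corresponding positive eigenfunction by $\psi$.

\begin{lemma}\label{choice}
There is a bounded positive solution $w$ of \eqref{profile} such that $|y|^\alpha w(y)\to\ell\in(0,L)$ as $|y|\to\infty$, and
\begin{equation}\label{lambda}
(1+\gamma)(\lambda-2)\ge\lambda+1 .
\end{equation}
\end{lemma}

\begin{proof}
The zeros in Theorem~C are simple, by uniqueness for the radial equation, and $w_j<Lr^{-\alpha}$ near $r=0$. Hence $\ell_j<L$ for even $j$.

Put $\eps_j:=w_j(0)^{-1/\alpha}\to0$. Along a subsequence of even $j$, the functions $\eps_j^\alpha w_j(\eps_jy)$ converge locally uniformly to a solution of $-\Delta W=W^p$ with $W(0)=1$. For $p<p_{JL}(k)$, this equation has no nontrivial stable solution in $\R^k$ \cite[Theorem 1]{F}. So there is $\varphi\in C_c^\infty(\R^k)$ with $\int|\nabla\varphi|^2<\int pW^{p-1}\varphi^2$. Using $\varphi(y/\eps_j)$ in the Rayleigh quotient, we obtain $\lambda\ge c\eps_j^{-2}$ for $w=w_j$ and large $j$. This gives \eqref{lambda}.
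\end{proof}

We fix this $w$, and note that $\lambda\ge5$. Since $w$ tends to zero at infinity, we can normalize $\psi$ so that
\begin{equation}\label{zeta}
pw^{p-1}\le\zeta:=1+\psi\qquad\text{in }\R^k.
\end{equation}
For $z<0$ we put $y:=\eta/\sqrt{|z|}$ and $s:=-\log|z|$. For any function $h$ we write $\widehat h:=|z|^{\alpha/2}h$. Define
\[
u_0:=|z|^{-\alpha/2}w(y),\qquad \Psi_0:=|z|^{-\lambda-\alpha/2}\psi(y),\qquad \cH:=\partial_z-\Delta_\eta-pu_0^{p-1}.
\]
Then $\partial_zu_0-\Delta_\eta u_0=u_0^p$. For $h=h(\eta,z)$ we have $\cH h=|z|^{-\alpha/2-1}(\partial_s-\cA)\widehat h$. In particular $\cH\Psi_0=0$.

\subsection{Approximate solutions}
In this subsection all functions depend only on $(\eta,z)$. They are defined for $z\le-Z$, where $Z$ may be increased finitely many times. Let $\cM^\theta$ be the set of smooth functions with
\[
|\nabla_\eta^i\partial_z^jh|\le C_{ij}|z|^{-\theta-j-i/2}\qquad\text{for all }i,j\ge0,
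\]
and let $\cS^\theta:=u_0\cM^\theta$.

The function $u_0$ is comparable to $(|\eta|^2+|z|)^{-\alpha/2}$. On each cylinder $B_{\sqrt{|z|}}(\eta)\times(2z,z]$ it is therefore comparable to a constant, and $u_0^{p-1}\le C/|z|$. Interior parabolic estimates on these cylinders give $|\nabla_\eta^i\partial_z^ju_0|\le C_{ij}|z|^{-j-i/2}u_0$. This has the following consequences.
\begin{itemize}
\item[(a)] $u_0^{p-1}\in\cM^1$, and $\partial_z$ maps $\cS^\theta$ into $\cS^{\theta+1}$.
\item[(b)] If $V\in u_0+\cS^{1/2}$, then $V^{p-1}-u_0^{p-1}\in\cM^{3/2}$. If also $h\in\cS^\theta$ with $\theta\ge1/2$, then $(V+h)^p-V^p-pu_0^{p-1}h\in\cS^{\theta+3/2}$.
\item[(c)] If $|h|\le C|z|^{-\theta}u_0$ and $\cH h\in\cS^{\theta+1}$, then $h\in\cS^\theta$.
\end{itemize}
For (b), write $V=u_0(1+h_1)$ with $h_1\in\cM^{1/2}$ and use Taylor's formula. For (c), use the interior estimates again.

\begin{lemma}\label{linear}
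We have $\psi\le Cw$ and $\Psi_0\in\cS^\lambda$. If $\theta\ge1$ and $g\in\cS^{\theta+1}$, then $\cH h=g$ has a solution $h\in\cS^{\theta-1/4}$.
\end{lemma}

\begin{proof}
Choose $\mu\in[\theta-1/4,\theta]$ outside the spectrum of $\cA$. Let $\Pi_\pm$ be the spectral projections for the eigenvalues above and below $\mu$. The function $G:=|z|^{\alpha/2+1}g$ satisfies $|G|\le Ce^{\mu s}w$ for $s\le s_0$. Set
\[
f(s):=\int_{-\infty}^se^{(s-t)\cA}\Pi_-G(t)\,dt-\int_s^{s_0}e^{(s-t)\cA}\Pi_+G(t)\,dt.
\]
Then $f_s-\cA f=G$ and $\|f(s)\|\le Ce^{\mu s}$, where $\|\cdot\|$ is the weighted $L^2$ norm.

Choose $R_0$ with $pw^{p-1}\le\mu/2$ for $|y|\ge R_0$. Local parabolic estimates give $|f|\le Ce^{\mu s}$ for $|y|\le R_0$. Since $\cA w=(p-1)w^p$, we have
\[
(\partial_s-\cA)(e^{\mu s}w)\ge\frac\mu2e^{\mu s}w\qquad\text{for }|y|\ge R_0.
\]
For large $C_1$, the function $f_1:=(\pm f-C_1e^{\mu s}w)_+$ therefore vanishes for $|y|\le R_0$, and
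\[
(\partial_s-\cA)(\pm f-C_1e^{\mu s}w)\le0\qquad\text{for }|y|\ge R_0.
\]
Testing with $f_1e^{-|y|^2/4}$ gives $\frac d{ds}\|f_1\|^2\le\mu\|f_1\|^2$. Since $e^{-\mu s}\|f_1\|^2\to0$ as $s\to-\infty$, we conclude that $f_1\equiv0$. Thus $|f|\le C_1e^{\mu s}w$, and $h:=|z|^{-\alpha/2}f$ belongs to $\cS^\mu$ by (c).

The same comparison applies to $f=e^{\lambda s}\psi$, with $G=0$ and $\mu=\lambda$. It gives the first assertion.
\end{proof}

\begin{lemma}\label{approx}
There exist $V\in u_0+\cS^{1/2}$, $\Psi\in\Psi_0+\cS^{\lambda+1/4}$ and $\Theta\in\cS^{\lambda-2}$ such that
\[
\cP V,\qquad \cH_V\Psi,\qquad \cH_V\Theta-2m\Psi\qquad\text{all belong to }\cS^{2\lambda+2}.
\]
\end{lemma}

\begin{proof}
We have $\cP u_0=-\partial_z^2u_0\in\cS^2$. Suppose that $V\in u_0+\cS^{1/2}$ and $\cP V\in\cS^{\theta+1}$ with $\theta\ge1$. Take $h\in\cS^{\theta-1/4}$ with $\cH h=-\cP V$. By (a) and (b),
\[
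\cP(V+h)=-h_{zz}-\big((V+h)^p-V^p-pu_0^{p-1}h\big)\in\cS^{\theta+5/4}.
\]
Each such correction gains $1/4$, so finitely many of them produce $V$.

For this $V$, the operator $\cH_V-\cH$ maps $\cS^\theta$ into $\cS^{\theta+3/2}$. The same iteration shows that for $g\in\cS^{\theta+1}$ with $\theta\ge1$, there is $h\in\cS^{\theta-1/4}$ with $\cH_Vh-g\in\cS^{2\lambda+2}$. Taking $g=-\cH_V\Psi_0\in\cS^{\lambda+3/2}$ gives $\Psi=\Psi_0+h$. Taking $g=2m\Psi\in\cS^\lambda$ gives $\Theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th4}}
For a large parameter $T$, define
\[
b(\xi):=T^\lambda+|\xi|^2,\qquad \tau(\xi):=b(\xi)^{1/\lambda},\qquad
\nu:=\frac{b+z^2}{|z|^\lambda}\quad(z<0).
\]
For fixed $\xi$, the function $\nu$ increases from $0$ to $\infty$ as $z$ runs through $(-\infty,0)$. It satisfies
\begin{equation}\label{nu}
\lambda-2\le\frac{|z|\nu_z}\nu\le\lambda,\qquad
|\nabla_\xi\nu|\le\frac\nu{|z|},\qquad
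|\nu_{zz}|+|\Delta_\xi\nu|\le\frac{C\nu}{z^2}.
\end{equation}

The upper barrier will change its form at levels $\nu_0<\nu_1<\nu_2<\nu_3$. These levels and all other constants are independent of $T$, which is chosen last. On $\{\nu\le\nu_3\}$ we have $|z|\ge\nu_3^{-1/\lambda}\tau\ge\nu_3^{-1/\lambda}T$. The symbol $o(1)$ denotes a quantity that tends to zero as $T\to\infty$, uniformly on this set. For instance,
\begin{equation}\label{ratio}
(\tau/|z|)^\lambda=\nu-|z|^{2-\lambda}=\nu-o(1).
\end{equation}

Fix $\ell<\ell_0<\ell_1<\ell_2<L$, and $R$ such that $w\le\ell_0|y|^{-\alpha}$ for $|y|\ge R$. The function
\[
S:=\ell_1|\eta|^{-\alpha}
\]
satisfies $\cP S>0$ for $\eta\ne0$, and $\widehat S=\ell_1|y|^{-\alpha}$.

\smallskip
{\it Step 1. Basic estimates.} Put $\Phi:=b\Psi+\Theta$. By Lemmas~\ref{linear} and \ref{approx},
\begin{equation}\label{size}
\widehat V=(1+o(1))w,\qquad |\widehat\Phi|\le C\nu w,\qquad \widehat\Phi=\nu\psi+o(1)w,
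\end{equation}
where $C$ depends only on $\Psi$ and $\Theta$. Since $\Delta_\xi b=2m$, we have $\cH_V\Phi=b\,\cH_V\Psi+\cH_V\Theta-2m\Psi$. Using $b\le\nu|z|^\lambda$ and $\nu^\gamma\ge|z|^{-\lambda}$, we get
\begin{equation}\label{res}
|\cP V|+|\cH_V\Phi|\le Cb|z|^{-\alpha/2-2\lambda-2}=o(1)\,\nu^{1+\gamma}|z|^{-\alpha/2-1}.
\end{equation}

Let $f$ be a fixed linear combination of $1$, $w$ and $\psi$. Since $u_0\in\cS^0$ and $\Psi_0\in\cS^\lambda$, we have $|\partial_z^j(|z|^{-\alpha/2}f(y))|\le C|z|^{-\alpha/2-j}$ for $j\le2$. Together with \eqref{nu}, this gives, for each fixed $\theta\in\R$,
\begin{equation}\label{formula}
(\partial_z-\Delta)\big(|z|^{-\alpha/2}\nu^\theta f(y)\big)
=|z|^{-\alpha/2-1}\nu^\theta\Big(\theta\frac{|z|\nu_z}\nu f-\cA_0f+o(1)\Big).
\end{equation}

We apply this to $E:=|z|^{-\alpha/2}\nu^{1+\gamma}\zeta(y)$. By \eqref{lambda}, \eqref{nu} and \eqref{zeta},
\[
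(1+\gamma)\frac{|z|\nu_z}\nu\zeta-\cA\zeta\ge(\lambda+1)\zeta-\cA\zeta
=\lambda+\frac\alpha2+\zeta-pw^{p-1}\ge\lambda.
\]
Since $|z|V^{p-1}=w^{p-1}+o(1)$, it follows that for large $T$
\begin{equation}\label{E}
\cH_VE\ge\nu^{1+\gamma}|z|^{-\alpha/2-1}.
\end{equation}

We shall also use two properties of $\cN$. First, $\cN(V,h)=|z|^{-\alpha/2-1}\cN(\widehat V,\widehat h)$. Second,
\begin{equation}\label{N}
\cN(a,h)\le C|h|^{1+\gamma}\qquad\text{for $a$ and $h$ in bounded sets.}
\end{equation}

\smallskip
{\it Step 2. Leaving the self-similar solution.} For $B\ge1$ let
\[
V_1:=V-\Phi+BE,\qquad \nu_1:=B^{-1/\gamma}.
\]
On $\{\nu\le\nu_1\}$ we have $B\nu^\gamma\le1$, so $|-\widehat\Phi+B\widehat E|\le C\nu$ with $C$ independent of $B$. By \eqref{size}, $V_1>0$ on this set if $B$ is large. From \eqref{taylor} and \eqref{res}, \eqref{E}, \eqref{N},
\[
\cP V_1\ge\big(B-C'-o(1)\big)\nu^{1+\gamma}|z|^{-\alpha/2-1},
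\]
with $C'$ independent of $B$. We fix $B$ so large that $V_1>0$ and $\cP V_1>0$ on $\{\nu\le\nu_1\}$ for large $T$. Note that
\begin{equation}\label{V1}
\widehat V_1=w-\nu\psi+B\nu^{1+\gamma}\zeta+o(1).
\end{equation}

\smallskip
{\it Step 3. Decay in self-similar variables.} For small $\nu_0\in(0,\nu_1)$ put
\[
\eps:=2B\nu_0^{1+\gamma}\|\zeta\|_\infty,\qquad \tilde w:=w-\nu_0\psi+\eps.
\]
For small $\nu_0$ we have $\nu_0\psi\le w$, so $\eps\le\tilde w\le w+\eps$. Moreover
\[
-\cA_0\tilde w-\tilde w^p=\lambda\nu_0\psi+\eps\Big(\frac\alpha2-pw^{p-1}\Big)-\cN(w,\eps-\nu_0\psi).
\]
On the bounded set where $pw^{p-1}>\alpha/8$, the function $\psi$ has a positive lower bound. Also $\eps/\nu_0\to0$ as $\nu_0\to0$. Thus, for small $\nu_0$,
\[
\eps pw^{p-1}\le\nu_0\psi+\alpha\eps/8\qquad\text{in }\R^k.
\]
By \eqref{N}, the term $\cN(w,\eps-\nu_0\psi)$ has the same upper bound for small $\nu_0$. We can therefore fix $\nu_0$ such that
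\begin{equation}\label{wtilde}
-\cA_0\tilde w-\tilde w^p\ge\frac{\alpha\eps}4,\qquad \eps<\nu_1,\qquad \eps<(\ell_1-\ell_0)R^{-\alpha}.
\end{equation}

Next fix $\delta\in(0,\alpha/(2\lambda))$ with $\delta\lambda\|\tilde w\|_\infty\le\alpha\eps/8$, and set
\[
V_2:=|z|^{-\alpha/2}(\nu_0/\nu)^\delta\,\tilde w(y).
\]
By \eqref{formula}, \eqref{nu} and \eqref{wtilde}, on $\{\nu_0\le\nu\le\nu_3\}$ we have
\[
\cP V_2\ge|z|^{-\alpha/2-1}(\nu_0/\nu)^\delta\Big(\frac{\alpha\eps}8-o(1)\Big)>0.
\]

On $\{\nu=\nu_0\}$, \eqref{V1} gives $\widehat V_1\le\tilde w-\eps/2+o(1)$, so $V_1<V_2$. On $\{\nu=\nu_1\}$, it gives $\widehat V_1=w+\nu_1+o(1)>w+\eps$, so $V_2<V_1$. Define
\[
G:=\begin{cases}V_1&\text{if }\nu\le\nu_0,\\ \min\{V_1,V_2\}&\text{if }\nu_0\le\nu\le\nu_1,\\ V_2&\text{if }\nu_1\le\nu\le\nu_3.\end{cases}
\]
In all three cases $\widehat G\le w+\eps$. Hence, by \eqref{wtilde},
\begin{equation}\label{GS}
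G<S\qquad\text{on }\{|y|=R\}.
\end{equation}

\smallskip
{\it Step 4. The region behind the pulse.} Fix $\nu_2>2^\lambda+1$ such that
\begin{equation}\label{nu2}
(\nu_0/\nu_2)^\delta\|\tilde w\|_\infty<\ell_1R^{-\alpha}.
\end{equation}
Then fix $\beta>0$ so small that
\begin{equation}\label{beta}
\frac{\alpha\beta}2<L^{p-1}-\ell_2^{p-1},\qquad
\ell_2\big(1+\beta\nu_2^{1/\lambda}R^{-2}\big)^{-\alpha/2}>\ell_1.
\end{equation}
By \eqref{ratio} and the monotonicity of $\nu$, we have $z\ge-\tau/2$ on the set $\Sigma:=\{\nu\ge\nu_2\}\cup\{z\ge0\}$. On $\Sigma$ we define
\[
V_3:=\ell_2q^{-\alpha/2},\qquad q:=|\eta|^2+\beta(z+\tau(\xi))\ge\beta T/2.
\]
A direct computation gives $-\Delta_\eta q^{-\alpha/2}\ge L^{p-1}q^{-\alpha/2-1}$, and
\[
\frac{\cP V_3}{\ell_2q^{-\alpha/2-1}}\ge L^{p-1}-\ell_2^{p-1}-\frac{\alpha\beta}2
-C\Big(\frac{1+|\nabla\tau|^2}q+|\Delta\tau|\Big).
\]
Since $\lambda>2$, both $\nabla\tau$ and $\Delta\tau$ tend to zero uniformly as $T\to\infty$. So $\cP V_3>0$ on $\Sigma$ for large $T$.

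On $\{\nu=\nu_2\}$ we have $\tau/|z|\le\nu_2^{1/\lambda}$. Thus \eqref{nu2} and \eqref{beta} give
\begin{equation}\label{ord2}
\min\{\widehat V_2,\widehat S\}\le\ell_1\max\{|y|,R\}^{-\alpha}
<\ell_2\big(|y|^2+\beta\nu_2^{1/\lambda}\big)^{-\alpha/2}\le\widehat V_3.
\end{equation}
On the same set, \eqref{nu2} gives $V_2<S$ for $|y|\le R$.

Finally, since $\delta<\alpha/(2\lambda)$, we can fix $\nu_3>\nu_2$ with
\[
\ell_2(\beta/2)^{-\alpha/2}(\nu_3/2)^{-\alpha/(2\lambda)}<\eps(\nu_0/\nu_3)^\delta.
\]
On $\{\nu=\nu_3\}$, the left-hand side is at least $\widehat V_3$, by \eqref{ratio}. The right-hand side is at most $\widehat V_2$. Hence
\begin{equation}\label{ord3}
V_3<V_2\qquad\text{on }\{\nu=\nu_3\}.
\end{equation}

\smallskip
{\it Step 5. The upper barrier.} For large $T$, define
\[
\overline U:=\begin{cases}
G&\text{if }\nu\le\nu_2,\ |y|\le R,\\
\min\{G,S\}&\text{if }\nu\le\nu_2,\ |y|\ge R,\\
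\min\{V_2,V_3,S\}&\text{if }\nu_2\le\nu\le\nu_3,\\
\min\{V_3,S\}&\text{if }\nu\ge\nu_3\text{ or }z\ge0.
\end{cases}
\]
The strict inequalities of Steps 3 and 4 show that, at each interface, the function which is added or removed does not realize the minimum. So $\overline U$ is locally the minimum of finitely many smooth supersolutions. Furthermore,
\begin{equation}\label{decay}
\overline U\le C\big(|\eta|^2+|z|+\tau(\xi)\big)^{-\alpha/2}\qquad\text{in }\R^N.
\end{equation}
Indeed, on $\Sigma$ this follows from $\overline U\le V_3$ and $z\ge-\tau/2$. On $\{\nu\le\nu_2\}$ we have $|z|\ge\nu_2^{-1/\lambda}\tau$ and $\overline U\le C|z|^{-\alpha/2}$, while $\overline U\le S$ if $|\eta|\ge R\sqrt{|z|}$. In particular $\overline U$ is bounded, and it is an upper barrier.

\smallskip
{\it Step 6. The lower barrier and conclusion.} Fix $B'\ge1$ with $B'\nu_0^{1+\gamma}>2\|w\|_\infty$, and put
\[
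V_0:=V-\Phi-B'E\qquad\text{on }\{\nu\le\nu_0\}.
\]
Wherever $V_0>0$, we have $\cP V_0<0$, by \eqref{taylor}, \eqref{res}, \eqref{E} and $\cN\ge0$. By \eqref{size},
\[
\widehat V_0\le(1+o(1))w-B'\nu^{1+\gamma}.
\]
Hence $V_0<0$ on $\{\nu=\nu_0\}$, and $V_0<S$ for $|y|\ge R$. Clearly $V_0<V_1$.

Let $\underline U:=(V_0)_+$ on $\{\nu\le\nu_0\}$, and $\underline U:=0$ elsewhere. Then $\underline U$ is a lower barrier and $\underline U\le\overline U$.

Now fix $T$ so large that all the above holds. If $\eta=0$, $\xi=0$ and $z\to-\infty$, then $\nu\to0$ and $\widehat V_0\to w(0)>0$. So $\underline U\not\equiv0$, and Lemma~\ref{barrier} provides a positive solution $U\le\overline U$ of \eqref{tw}. By \eqref{decay},
\[
U\le C\big(1+|\eta|^2+|z|+|\xi|^{2/\lambda}\big)^{-1/(p-1)}.
\]
This proves the first estimate of the theorem. It also proves the second, because $k=n$ when $p<p_{JL}(n)$. \qed

\appendix
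\section{}
Let $\overline U\ge0$ be bounded and locally Lipschitz in $\R^N$. We call it an \emph{upper barrier} if, for every $X$, there is a $C^2$ function $h$ near $X$ with
\[
h\ge\overline U,\qquad h(X)=\overline U(X),\qquad \cP h(X)\ge0.
\]
\emph{Lower barriers} are defined by reversing the two displayed inequalities. The next lemma is the classical monotone iteration.

\begin{lemma}\label{barrier}
Let $\underline U\le\overline U$ be a lower and an upper barrier, with $\underline U\not\equiv0$. Then \eqref{tw} has a positive classical solution $U$ with $\underline U\le U\le\overline U$. If $\overline U$ is radial in $x'$ and nonincreasing in $z$, so is $U$.
\end{lemma}

\begin{proof}
The operator $\mathcal L:=\partial_z-\Delta+1$ has a positive integrable fundamental solution $\Gamma$, which is radial in $x'$. The map $\mathcal Kv:=\Gamma*(v^p+v)$ preserves order. The function $\chi:=N+1+\sqrt{1+|X|^2}$ satisfies $\mathcal L\chi>0$.

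Suppose that, for some $\eps>0$, the function $\mathcal K\overline U-\overline U-\eps\chi$ has a positive maximum at $X$. Let $h$ be as in the definition of an upper barrier. Then $\phi:=\mathcal K\overline U-h-\eps\chi$ has a positive local maximum at $X$, so $\mathcal L\phi(X)>0$. But
\[
\mathcal L\phi(X)=-\cP h(X)-\eps\mathcal L\chi(X)<0.
\]
This contradiction shows that $\mathcal K\overline U\le\overline U$. In the same way, $\mathcal K\underline U\ge\underline U$.

Hence $\mathcal K^j\overline U$ decreases to a fixed point $U\ge\underline U$ of $\mathcal K$. It is positive because $\Gamma>0$, and it is a classical solution by elliptic regularity. The map $\mathcal K$ preserves radial symmetry in $x'$ and monotonicity in $z$.
\end{proof}

The last result is an energy argument in the spirit of \cite{GSl}.

\begin{proposition}\label{low}
Let $N\in\{2,3\}$. Let $f\in C^1([0,\infty))$ vanish at $0$ and be monotone on some interval $[0,s_0]$. If $U\ge0$ solves $U_z-\Delta U=f(U)$ in $\R^N$ and tends to zero at infinity, then $U\equiv0$.
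\end{proposition}

\begin{proof}
Let $F$ be the primitive of $f$ with $F(0)=0$, and let $\omega$ be given by \eqref{weight}. Testing the equation with $\omega$, we get
\[
\Big|\int f(U)\omega\Big|\le CR^{-2}\int U\omega=o(R^n)\qquad\text{as }R\to\infty.
\]
Outside a compact set, $f(U)$ has a fixed sign and $|F(U)|\le U|f(U)|$. Therefore $\int(|Uf(U)|+|F(U)|)\omega=o(R^n)$. The analogue of \eqref{en1} gives $\int|\nabla U|^2\omega=o(R^n)$, and that of \eqref{en2} gives $\int U_z^2\omega=o(R^{n-2})$. Since $n\le2$, it follows that $U_z\equiv0$, and so $U\equiv0$.
\end{proof}

\end{document}
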